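\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vdim}{vdim}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\vv}{\mathrm{virt}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
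\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Cbar}{\overline{C}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sw}{\mathsf{w}}

\title[Splitting the virtual class for twisted stable maps]{A splitting of the virtual class for\\ twisted stable maps of any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cX$ be a smooth proper Deligne--Mumford stack with projective coarse space. In every genus, we split the virtual class of the space of twisted stable maps to $\cX$ into a reduced class and explicit ghost classes. Each ghost class has the strong virtual push-forward property, whatever the dimension of $\cX$. For Calabi--Yau threefold orbifolds this gives a universal cycle-level relation between standard and reduced Gromov--Witten invariants. When the sectors of age one are curves of transverse type $A$, we find the relation in closed form: the ghosts contribute a power of $\sin(u/2)/(u/2)$ and the inverse mirror map of $[\CC^2/\mu_r]$.
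\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cX$ be a smooth proper Deligne--Mumford stack over $\CC$ with projective coarse space $X$, and let $\beta\neq 0$ be a curve class. The space $M=\Mbar_{g,n}(\cX,\beta)$ of twisted stable maps carries a virtual class \cite{AV,AGV}. A \emph{ghost} of a stable map is a maximal connected subcurve that is contracted in $X$. Maps with ghosts often cannot be smoothed, and through them simpler curves contribute to Gromov--Witten invariants.

When $\cX$ is a variety and $g=1$, Coates and Manolache \cite{CM} isolate these contributions in the Chow group. They split the virtual class on a blow-up of $M$, prove a push-forward property of the ghost terms for threefolds, and deduce the Li--Zinger formula. We extend these results to any genus and to orbifold targets, and the push-forward property to any dimension. Passing to orbifolds changes the problem. A ghost now carries a finite Galois cover, and the obstruction to smoothing comes from the cover. So there are ghost terms even in genus zero.

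For a vector bundle $E$ and a line bundle $L$ put $\ctop(E-L)=c_{\rk E-1}(E-L)$. This is zero if $E=0$.

\begin{theorem}\label{thm:split}
For all $\cX$, $g$, $n$ and $\beta\ne0$ there is a projective morphism $p\colon\tM\to M$, pulled back from a sequence of blow-ups of a stack of curves, with $p_*[\tM]^\vv=[M]^\vv$. The stack $\tM$ is a finite union of closed substacks $\tM^0$ and $\tM^\lambda$, $\lambda\in I$. Each of them parametrises finite maps to $\cX$ from a flat family of reduced stacky curves, and has the corresponding virtual class. In $A_*(\tM)$,
\begin{equation}\label{eq:split}
[\tM]^\vv=[\tM^0]^\vv+\sum_{\lambda\in I}m_\lambda\,\ctop(E_\lambda-L_\lambda)\cap[\tM^\lambda]^\vv .
\end{equation}
\end{theorem}

\noindent The positive integers $m_\lambda$, the vector bundles $E_\lambda$ and the line bundles $L_\lambda$ are given in \S\ref{sec:main}. The stack $\tM^\lambda$ lies over an exceptional divisor $F_\lambda$, along which every curve has a ghost. We call $[M]^\red=p_*[\tM^0]^\vv$ the \emph{reduced class}.

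The \emph{core} of a stable map is, roughly, what is left when each ghost is replaced by the classifying stack of its monodromy group. Spaces $N$ of maps from cores have reduced versions $\tN^0$ too.

\begin{theorem}\label{thm:push}
Let $\lambda\in I$. After a projective, generically finite base change $F'\to F_\lambda$, there is a proper quasi-smooth morphism
\[
q\colon\tM^\lambda\times_{F_\lambda}F'\to\tN^0
\]
to a reduced space of maps from cores, and $q^![\tN^0]^\vv$ is the virtual class of the source. In particular $q$ has the strong virtual push-forward property.
\end{theorem}

Now let $\cX$ be a threefold all of whose twisted sectors have age at least one. Every Calabi--Yau threefold orbifold with trivial generic stabiliser is of this kind. Let $M^1_{g,n}\subset\Mbar_{g,n}(\cX,\beta)$ be the open and closed substack on which all markings have age one. Its virtual dimension is $d=c_1(T_\cX)\cdot\beta$. Write $\varpi$ for the map that records the image cycle in $\Chow(X)$, together with the image in $X$ and the sector of each marking.

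A \emph{type} $\tau$ is a connected bipartite graph. Its \emph{live} vertices $i$ are labelled by a genus $h_i$ and a class $\beta_i\neq0$. Its \emph{special} vertices $v$ are labelled by a finite subgroup $H_v\subset GL(V)$, where $V=\CC^3$. An edge $e$ at $v$ is labelled by a conjugacy class $c_e$ of $H_v$. The $n$ markings are attached to vertices and labelled by their monodromy. We call $\tau$ \emph{tight} if all $c_e$ have age one and
\[
\dim V^{H_v}=\sum_{e\text{ at }v}\dim V^{c_e}\qquad\text{for all }v .
\]
Let $N_\tau$ parametrise one twisted stable map for each live vertex, glued at representable points $BH_v\to\cX$ as $\tau$ prescribes. For tight $\tau$ it is proper and \'etale over the product of the moduli spaces of the live vertices. Let $[N_\tau]^\red$ be the pull-back of the product of their reduced classes.

\begin{theorem}\label{thm:universal}
There are rational numbers $w_g(\tau)$, independent of $\cX$ and depending on the $\beta_i$ only through $c_1(T_\cX)\cdot\beta_i$, such that
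\[
\varpi_*[M^1_{g,n}]^\vv=\varpi_*[M^1_{g,n}]^\red+\sum_{\tau}w_g(\tau)\,\varpi_*[N_\tau]^\red
\]
in the Chow group. The sum is finite and runs over tight types. At each live vertex the triple (degree, genus, valence) is lexicographically smaller than $(\deg\beta,g,n)$.
\end{theorem}

\noindent So for a Calabi--Yau threefold orbifold, the standard and the reduced invariants with insertions from the age one sectors determine each other.

Suppose further that every sector of age one is a curve, at whose general point the stabiliser of $\cX$ is cyclic. This allows all terminal quotient points and all stabilisers contained in $SO(3)$. Identify such a cyclic stabiliser with $\mu_r$ acting with weights $(1,-1,0)$. Let $t$ assign to each sector of age one a class in $A^*(X)$, with formal variables as coefficients. Along a given curve write $t_k$ for the value of $t$ on the sector of $e^{2\pi ik/r}$. Define a new assignment $x(t)$ by
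\begin{equation}\label{eq:mirror}
\kappa^r+\sum_{k=1}^{r-1}x_k\kappa^k+1=\prod_{\zeta^r=-1}\Big(\kappa-\zeta\exp\Big(\frac1r\sum_{k=1}^{r-1}\zeta^kt_k\Big)\Big).
\end{equation}
The identification with $\mu_r$ is unique up to inversion, and $x(t)$ does not depend on it. For $r=2$ we get $x=2\sin(t/2)$. Let $\sF_{g,\beta}(t)$ be the push-forward to $\Chow(X)$ of
\[
\sum_{n\ge0}\frac1{n!}\,\ev_1^*t\cdots\ev_n^*t\cap[M^1_{g,n}]^\vv ,
\]
and define $\sF^\red_{g,\beta}(t)$ in the same way from the reduced classes.

\begin{theorem}\label{thm:closed}
Under these assumptions,
\[
\sum_{g\ge0}u^{2g}\,\sF_{g,\beta}(t)=\sum_{h\ge0}u^{2h}\Big(\frac{\sin(u/2)}{u/2}\Big)^{2h-2+d}\,\sF^\red_{h,\beta}\big(x(t)\big).
\]
\end{theorem}

\noindent In the Calabi--Yau case the first two coefficients are
\[
\sF_{0,\beta}(t)=\sF_{0,\beta}^\red(x(t)),\qquad
\sF_{1,\beta}(t)=\sF_{1,\beta}^\red(x(t))+\tfrac1{12}\sF_{0,\beta}(t).
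\]
For a variety the second of these is \cite[Theorem~1.3]{CM}. We do not have a closed formula for $w_g(\tau)$ when an element of age one has an isolated fixed point, or along curves of transverse type $D$ or $E$.

\subsection*{Outline of the proof}

We first build a stack of curves that remembers the monodromy of the ghosts. Over it the universal curve has a representable contraction $\rho\colon C\to Y$, and a map from $C$ to $\cX$ is the same as a map from the derived algebra $\cA=R\rho_*\cO_C$. The sheaf $H^1(\cA)$ is responsible for the ghost terms, and we remove it in finitely many steps. In each step we blow up the locus where this sheaf is largest and modify $\cA$ along the exceptional divisor.

Maps from each of the modified algebras have a perfect obstruction theory. Deformation to the normal cone shows that one modification changes the virtual class by one Chern class. The last algebra is the structure sheaf of a flat family of curves, and it defines $\tM^0$. No local equations for $M$ are needed.

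Over $F_\lambda$ the core is a partial normalisation of the contracted curve. This gives Theorem~\ref{thm:push}. For threefolds a dimension count leaves only the tight types. Their coefficients depend only on a curve and a vector bundle on it, so they can be computed on convenient targets. A degeneration of conic bundles shows that in type $A$ they are products of local factors. On $\pp^1\times[\CC^2/\mu_r]$ these factors must be an isometry between two explicit flat metrics, and this determines them.

\subsection*{Relation to other works}

Reduced invariants of genus one were introduced by Zinger, who compared them with the standard ones \cite{Z1,Z2}; see also \cite{LZ,VZ}. Algebraic comparisons are due to Chang--Li \cite{CL} for the quintic, to Lee--Oh \cite{LO} for complete intersections, and to Coates--Manolache \cite{CM}. Lee--Li--Oh \cite{LLO} treat quasimaps of genus two. Cobos Rabano--Mann--Manolache--Picciotto \cite{CMMP} define reduced invariants in all genera for certain GIT quotients, under a hypothesis on the degree, and decompose the virtual class using maps with fields. Symplectic constructions in all genera were given by Ekholm--Shende \cite{ES}, who also relate their counts to Gromov--Witten invariants, and by Xu \cite{Xu}. These works concern manifolds.

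For a variety, Theorem~\ref{thm:closed} has the shape conjectured for threefolds; see the introduction of \cite{CMMP}. In genus one our reduced class is that of \cite{CM} (Remark~\ref{rem:genusone}). We do not compare the ghost terms one by one with those of \cite{CM}. For $g\geq2$ we do not claim that our reduced class equals those of \cite{CMMP,ES,Xu}. Gopakumar--Vafa invariants of local orbifolds of type $A$ are studied in \cite{BP}.

Several ideas below come from elsewhere. The blow-ups are a version of the Hu--Li diagonalisation \cite{HL}, performed on a stack of curves as in \cite{CMMP}. The modification of $\cA$ is the d\'ecalage of \cite{BO}, for a complex of length two. Cutting out a main component by factorisation through a contracted curve goes back to \cite{RSW,BC}. Zhao \cite{Zh} compares virtual classes by means of derived blow-ups. The sine factor is Pandharipande's \cite{Pa}, and the change of variables \eqref{eq:mirror} is the inverse of the mirror map for $[\CC^2/\mu_r]$ in \cite{CCIT}.

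\section{Notation}

\begin{center}
\begin{tabular}{ll}
\toprule
$C\to S$ & a coloured family of curves\\
$S^+\to S$ & the stack of monodromy data\\
$\rho\colon C\to Y$ & the contraction of the ghosts over $S^+$\\
$\widetilde S\to S^+$ & the blow-up of Proposition~\ref{prop:blowup}\\
$\cA$, $M(\cA)$ & an intermediate algebra and its space of maps to $\cX$\\
$\Cbar$ & a flat contraction of $C$\\
$\frM$, $\frS$ & the stacks of coloured twisted curves and of cores\\
$C^\ell$, $C^\circ$ & the live part of a core and the pinched curve\\
$\pi$, $f$ & the projection to the base and the universal map\\
\bottomrule
\end{tabular}
\end{center}
\medskip

Chow groups have rational coefficients. Spaces of maps carry their derived structures. When we call one a closed substack of another, we refer to the classical truncations. A subscript denotes base change, which is derived for complexes.

A quasi-smooth morphism $\mu\colon M\to T$ of Deligne--Mumford type has a virtual pull-back $\mu^!$. It is functorial, and it commutes with proper push-forward and with Gysin maps \cite{KKP,Ma1,Kh}. If $T$ has pure dimension, then $[M]^\vv=\mu^![T]$ is the class of \cite{BF}.\footnote{An unmarked curve of genus one has a non-affine automorphism group. To stay within stacks with affine stabilisers, one may replace $T$ by the Picard stack of the coarse curve. This is smooth over $T$, and an ample line bundle on $X$ lifts $\mu$ to it.} In particular, under a projective base change of generic degree $k$, the virtual class pushes forward to $k$ times the virtual class.

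Let $q\colon M'\to N'$ be proper, and put $k=\vdim M'-\vdim N'$. Following \cite{Ma2}, we say that $q$ has the \emph{strong virtual push-forward property} if, for $\gamma\in A^j(M')$, the class $q_*(\gamma\cap[M']^\vv)$ is zero when $j<k$ and is a locally constant multiple of $[N']^\vv$ when $j=k$.

\section{Contracting the ghosts}

A \emph{family of curves} is a proper flat morphism $C\to S$ of Deligne--Mumford type whose geometric fibres are reduced connected curves with finitely many stacky points. We take $S$ to be an algebraic stack of finite type.

\begin{definition}
A \emph{colouring} singles out a non-empty set of \emph{live} components in each geometric fibre. We require that, locally on $S$, there are finitely many sections through the smooth non-stacky locus which meet exactly the live components. A \emph{ghost} is a connected component of the union of the other components.
\end{definition}

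Let $A$ be the sum of such local sections. The maps $R^1\pi_*\cO(kA)\to R^1\pi_*\cO((k+1)A)$ are surjective, hence bijective for $k\gg0$. So $\cO(kA)$ is relatively base point free on the coarse curve $|C|$ for $k\gg0$. The Stein factorisation $|C|\to Y_0$ of the resulting map contracts the ghosts and is an isomorphism elsewhere. It is independent of $A$ and commutes with flat base change, so it is defined over all of $S$. For a geometric point $y$ of $Y_0$, let $C_y$ be the reduced fibre of $C$ over $y$.

Fix an integer $b$ that bounds the orders of the stabilisers in the fibres of $C$.

\begin{definition}
A \emph{monodromy datum} over $T\to S$ assigns to each geometric point $y$ of $Y_{0,T}$ the isomorphism class of a connected Galois \'etale cover $P_y\to C_y$ of degree at most $b$, with $P_y$ an algebraic space. We require that, \'etale locally on $Y_{0,T}$, there is a torsor $P\to C_T$ under a finite group whose restriction to each $C_y$ is a disjoint union of copies of $P_y$.
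\end{definition}

\begin{lemma}
Monodromy data are parametrised by a representable \'etale morphism $S^+\to S$ of finite type. It is an isomorphism over the curves without ghosts.
\end{lemma}

\begin{proof}
Monodromy data form an \'etale sheaf that commutes with filtered colimits of rings and is invariant under extensions of algebraically closed fields. Such a sheaf is represented by its espace \'etal\'e if, for every strictly henselian $T$, restriction to the closed point is bijective. We check this.

By proper base change, finite \'etale covers of $C_y$ and their morphisms extend uniquely over a small \'etale neighbourhood of $y$. Neighbourhoods of the points of the closed fibre cover $Y_{0,T}$, so restriction is injective. Let $Z\subset Y_{0,T}$ be the image of the ghosts and of the stacky points. It is finite over $T$, hence a disjoint union of henselian local schemes $Z_y$. Extend $P_y$ over an \'etale neighbourhood of $y$ in which the preimage of $Z$ is just $Z_y$. Outside $Z$ there is nothing to choose, so these extensions define a datum. Thus restriction is surjective.

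The groups $\pi_1(C_y)$ are finitely generated. So the fibres of $S^+\to S$ are finite, and their cardinality is constant on the finitely many strata of constant topological type. By Noetherian induction $S^+$ is quasi-compact. Finally, if $C_y$ is a gerbe over a point then $P_y$ must be a point.
\end{proof}

The morphism $S^+\to S$ need not be separated. This will do no harm.

\begin{construction}
Work on a smooth chart of $S^+$. Let $P$ be a local torsor inducing the datum, with group $G$. Let $P\to\overline P\to Y_0$ be the Stein factorisation, and put $Y=[\overline P/G]$.

Let $P'$ be another choice, with group $G'$. Then $P''=P\times_CP'$ induces the same datum, and $P''\to P$ is trivial over every fibre of $P\to\overline P$. So $G'$ acts freely on $\overline{P''}$ with quotient $\overline P$. By symmetry,
\[
[\overline P/G]=[\overline{P''}/(G\times G')]=[\overline{P'}/G'].
\]
Triple products give the cocycle condition. We obtain a proper morphism $Y\to S^+$ of Deligne--Mumford type and a proper representable morphism $\rho\colon C\to Y$. The fibres of $\rho$ are the connected spaces $P_y$, and $\rho$ is an isomorphism away from the ghosts.
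\end{construction}

\begin{lemma}\label{lem:factor}
Let $\mathcal Z$ be a separated Deligne--Mumford stack with stabilisers of order at most $b$. Let $\phi\colon C_T\to\mathcal Z$ be a representable morphism that contracts the ghosts. Then $\phi$ determines a lift $T\to S^+$. \'Etale locally on $Y_T$ it lifts to an affine \'etale chart of $\mathcal Z$. It factors uniquely through $\Spec\rho_*\cO_{C_T}$, by a representable morphism.
\end{lemma}

\begin{proof}
\'Etale locally on its coarse space, $\mathcal Z=[U/G]$ with $U$ affine and $G$ finite. By proper base change, $\phi$ lifts to such a chart over an \'etale neighbourhood of each point of $Y_{0,T}$. This gives a $G$-torsor $P$, which is an algebraic space, and an equivariant map $P\to U$. The cover $P_y$ corresponds to the kernel of $\pi_1(C_y)\to\Aut\phi(C_y)$, so it is independent of the chart.

Since $U$ is affine, $P\to U$ factors through the Stein factorisation of $P$. This gives the factorisation locally. The diagonal of $\mathcal Z$ is affine, so an isomorphism between two local factorisations over $C_T$ descends uniquely. Hence they glue.
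\end{proof}

\section{A sequence of blow-ups}

In general $Y$ is not flat over $S^+$, because of the sheaf $R^1\rho_*\cO_C$. We now remove this sheaf. Let $T\to S^+$ be of finite type.

\begin{definition}
An \emph{intermediate algebra} over $T$ is a quasi-coherent $E_\infty$-algebra $\cA$ on $Y_T$ with coherent cohomology, together with a morphism $\cA\to R\rho_*\cO_{C_T}$. We require that the cone $K$ is supported on the images of the ghosts, and that $\cA$ and $K$ have Tor-amplitude in $[0,1]$ over $T$.
\end{definition}

The algebra $R\rho_*\cO_{C_T}$ is an example, and the notion is stable under base change. Since $H^{-1}(K)=0$, the sheaf $H^0(\cA)$ is a subalgebra of $\rho_*\cO_{C_T}$. As $\rho$ has connected fibres, $\Spec H^0(\cA)\to Y_T$ is a universal homeomorphism. The sheaf $H^1(\cA)$ commutes with base change, and its support is quasi-finite over $T$. If it is flat over $T$, then $H^0(\cA)$ is flat, commutes with base change, and is again an intermediate algebra.

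If $H^1(\cA)=0$ we call $\Cbar=\Spec\cA$ a \emph{flat contraction} of $C_T$. The structure sheaf of each fibre $\Cbar_t$ embeds in $\rho_*\cO_{C_t}$. So the fibres are reduced, and $\Cbar\to T$ is a family of curves.

\begin{lemma}\label{lem:unique}
Suppose that $T$ is integral and that the generic curve has no ghosts. If a flat contraction exists, then it is $\Spec\rho_*\cO_{C_T}$.
\end{lemma}

\begin{proof}
The cokernel of $\cA\to\rho_*\cO_{C_T}$ is $H^0(K)$. It vanishes generically. It is torsion free over $T$, because $K$ has Tor-amplitude in $[0,1]$. So it is zero.
\end{proof}

\begin{construction}\label{con:modify}
Let $\cA$ be an intermediate algebra and put $Q=H^1(\cA)$. Let $F\subset T$ be an effective Cartier divisor such that the sheaf $Q|_F$ is flat over $F$. The \emph{modification of $\cA$ along $F$} is the homotopy fibre product
\[
\cA'=\cA\times_{\cA_F}H^0(\cA_F).
\]
There is a triangle $\cA'\to\cA\to Q|_F[-1]$. Its last term has Tor-amplitude in $[0,1]$ over $T$, and $Q\to Q|_F$ is surjective. So $\cA'$ is an intermediate algebra, with
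\[
H^0(\cA')=H^0(\cA),\qquad H^1(\cA')=\mathcal I_F\cdot Q .
\]
The construction commutes with any base change under which $F$ pulls back to a Cartier divisor.
\end{construction}

\begin{proposition}\label{prop:blowup}
Suppose that $S$ is smooth and that the curves without ghosts are dense. There is a canonical composite of blow-ups $\widetilde S\to S^+$, which is an isomorphism over those curves. It carries effective Cartier divisors $F_1,\dots,F_s$ and intermediate algebras $\cA_0,\dots,\cA_s$ such that $\cA_0=R\rho_*\cO_C$, each $\cA_j$ is the modification of $\cA_{j-1}$ along $F_j$, and $H^1(\cA_s)=0$.
\end{proposition}

\begin{proof}
Let $T$ be integral and let $\cA$ be an intermediate algebra such that $Q=H^1(\cA)$ is generically zero. For a geometric point $t$ put
\[
\ell(t)=\sum_{y\in Y_t}\frac{\dim(Q|_t)_y}{|\Aut y|}\in\tfrac1{b!}\Z ,
\]
with stalks taken in the \'etale topology. \'Etale locally around $t$, the sheaf $Q$ is a direct sum of $\Aut(y)$-equivariant modules $Q_y$ that are finite over $\cO_T$. At nearby points $t'$ we have $\ell(t')=\sum_y\dim(Q_y|_{t'})/|\Aut y|$.

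Suppose that the maximum $\ell_0$ of $\ell$ is positive and is attained at $t$. Choose presentation matrices $\phi_y$ of the $Q_y$ which vanish at $t$. Their entries cut out the closed substack on which $Q$ becomes flat with $\ell=\ell_0$. This description is intrinsic, so it defines a proper closed substack of $T$. Blow it up, and let $F$ be the exceptional divisor. Then $Q|_F$ is flat, and we can modify along $F$.

If $z$ is a local equation of $F$, then $\phi_y=z\psi_y$, and the entries of the $\psi_y$ together generate the unit ideal. Moreover $zQ_y\cong\operatorname{coker}\psi_y$. So for the modified algebra $\ell<\ell_0$ along $F$. Away from $F$ this was already true.

Start from $R\rho_*\cO_C$ on each component of $S^+$ and repeat. After finitely many steps $\ell=0$. Pull all divisors and algebras back to the last blow-up.
\end{proof}

The construction commutes with restriction to open substacks, if we ignore steps with empty centre.

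\section{Reduced Gromov--Witten invariants}

Let $S$ be as in Proposition~\ref{prop:blowup}, and let $b$ also bound the stabilisers of $\cX$. Let $M$ be an open substack of $\Map_S(C,\cX)$ consisting of representable maps that contract exactly the ghosts. Assume that $M$ is a proper Deligne--Mumford stack. Lemma~\ref{lem:factor} lifts $M\to S$ to $S^+$. A section of an \'etale morphism is open, so $M$ is open in $\Map_{S^+}(C,\cX)$. Put $M_T=M\times_{S^+}T$.

Let $\cA$ be an intermediate algebra over $T$. For a derived affine scheme $\Spec R\to T$, write $\Spec\cA_R$ for the \'etale topos of $Y_R$ ringed by $\cA_R$. This is a nonconnective spectral Deligne--Mumford stack in the sense of \cite{Lu}. Define $M(\cA)(R)$ to be the space of maps $\Spec\cA_R\to\cX$ whose composite with $C_R\to\Spec\cA_R$ lies in $M_T$. \'Etale locally on $Y_R$, such a map is an algebra map $\cO(U)\to\cA_R$, for an affine \'etale chart $U$ of $\cX$.

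\begin{proposition}\label{prop:moduli}
The functor $M(\cA)$ is represented by a derived stack that is quasi-smooth over $T$, with tangent complex
\[
R\pi_*(f^*T_\cX\otimes\cA).
\]
It is a closed substack of $M_T$, and its formation commutes with base change. If $\cA=R\rho_*\cO_{C_T}$ then $M(\cA)=M_T$. If $\Cbar=\Spec\cA$ is a flat contraction, then $M(\cA)$ is open in $\Map_T(\Cbar,\cX)$ and consists of finite maps.
\end{proposition}

\begin{proof}
We may assume that $T$ is affine. Let $R$ be an ordinary ring and let $f\in M_T(R)$. By Lemma~\ref{lem:factor}, $f$ is given locally by a ring map $\cO(U)\to\rho_*\cO_{C_R}$. The algebra $\cA_R$ has no negative cohomology, so maps $\cO(U)\to\cA_R$ are ring maps to the subalgebra $H^0(\cA_R)$. Hence $f$ has at most one lift to $M(\cA)$. It has one exactly when generators of $\cO(U)$ map to zero in $H^0(K_R)$.

The support of $K$ is quasi-finite over $T$. So, \'etale locally, $K$ is quasi-isomorphic over $\cO_T$ to a complex $K^0\to K^1$ of finite free modules. The condition is then the vanishing of finitely many elements of $K^0\otimes R$. Thus on ordinary rings $M(\cA)$ is a closed substack of $M_T$.

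The functor $R\mapsto\cA_R$ preserves fibre products along square-zero extensions. It also preserves limits of Postnikov towers, since $\cA$ is bounded. Neither operation changes the \'etale topos. So $M(\cA)$ is infinitesimally cohesive and nilcomplete. For a connective $R$-module $J$, the lifts of $f$ to $R\oplus J$ are the derivations of $f^{-1}\cO_\cX$ with values in $\cA_R\otimes_RJ$. They are computed by $R\pi_*(f^*T_\cX\otimes\cA_R)\otimes_RJ$.

The complex $R\pi_*(f^*T_\cX\otimes\cA_R)$ is perfect, because $Y$ is proper and $\cA$ has finite Tor-amplitude. Over a field its cohomology lies in degrees $0$ and $1$, because the fibre of $Y$ is a curve and $H^1(\cA)$ has finite support there. So $M(\cA)$ has a cotangent complex of amplitude $[-1,0]$. A nilcomplete, infinitesimally cohesive functor with a cotangent complex is representable if its restriction to ordinary rings is \cite[Theorem~18.1.0.2]{Lu}.

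For $\cA=R\rho_*\cO_{C_T}$, the map $M(\cA)\to M_T$ is an isomorphism on truncations and on tangent complexes, so it is an equivalence. For a flat contraction, openness holds by definition. The maps from $\Cbar$ are representable by the proof of Lemma~\ref{lem:factor} and contract no component, so they are finite.
\end{proof}

We write $M(\Cbar)$ for $M(\cA)$ when $\Cbar=\Spec\cA$ is a flat contraction.

\begin{lemma}\label{lem:excess}
Suppose that $T$ has pure dimension and that $Q=H^1(\cA)$ is flat over $T$. Put $\Cbar=\Spec H^0(\cA)$. Then $M(\Cbar)$ and $M(\cA)$ have the same truncation, $E=\pi_*(f^*T_\cX\otimes Q)$ is a vector bundle on it, and
\[
[M(\cA)]^\vv=\ctop(E)\cap[M(\Cbar)]^\vv .
\]
\end{lemma}

\begin{proof}
The truncations agree because $H^0(\cA)$ commutes with base change. The sheaf $E$ is locally free because $Q$ is flat with quasi-finite support. The map of tangent complexes has cone $E[-1]$. So the vector bundle stack of $M(\Cbar)$ is a subbundle of that of $M(\cA)$ with quotient $E$, compatibly with the embeddings of the intrinsic normal cone. The excess intersection formula gives the result.
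\end{proof}

\begin{definition}\label{def:reduced}
Put $\tM=M_{\widetilde S}$ and $\tM^0=M(\cA_s)$, and let $p\colon\tM\to M$ be the projection. The \emph{reduced class} is $[M]^\red=p_*[\tM^0]^\vv$. \emph{Reduced invariants} are integrals against it.
\end{definition}

By Lemma~\ref{lem:unique}, any projective birational model of $S^+$ that has a flat contraction gives the same class: compare the two on a common model.

To apply this to twisted stable maps, take $S=\frM$, defined as follows. It is the stack of coloured $n$-marked twisted curves of genus $g$ with at most $b$ live components, with stabilisers of order at most $b$, and with all other components stable. It is of finite type and is \'etale over the smooth stack of twisted curves \cite{Ol}. Smooth curves are dense in it. For $b\gg0$, colouring the non-contracted components makes $\Mbar_{g,n}(\cX,\beta)$ an open substack of $\Map_\frM(C,\cX)$. Increasing $b$ enlarges $\frM^+$ by an open immersion, and changes neither $\tM$ nor $\tM^0$.

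\begin{remark}\label{rem:genusone}
Let $\cX=X\subset\pp^k$ be a variety with normal bundle $\mathcal N$, and let $g=1$. A fibre $\Cbar$ of the flat contraction is reduced and connected of arithmetic genus one. If $f\colon\Cbar\to\pp^k$ is finite then $H^1(f^*\cO(1))=0$. Otherwise the generator of $H^0(\omega_{\Cbar})$ would vanish along a general hyperplane section. Hence $H^1(f^*T_{\pp^k})=0$, and $H^1(f^*\mathcal N)=0$ if $f$ lands in $X$.

So $\tM^0(\pp^k)$ is smooth over $\widetilde\frM$, and is the main component of $\tM(\pp^k)$. By functoriality, $[\tM^0(X)]^\vv$ is the virtual pull-back of its fundamental class with obstruction bundle $\pi_*f^*\mathcal N$. This is the definition of the reduced class in \cite[\S3]{CM}.
\end{remark}

\section{The main theorem}\label{sec:main}

We first compute the effect of a single modification.

\begin{proposition}\label{prop:step}
In Construction~\ref{con:modify}, suppose that $T$ is integral. Put $\Cbar=\Spec H^0(\cA_F)$ and $E=\pi_*(f^*T_\cX\otimes Q|_F)$. Then in $A_*(M(\cA))$,
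\[
[M(\cA)]^\vv=[M(\cA')]^\vv+\ctop\big(E-\cO(F)\big)\cap[M(\Cbar)]^\vv .
\]
\end{proposition}

\begin{proof}
Let $D$ be the blow-up of $T\times\pp^1$ along $F\times\{0\}$. Its fibre over $\infty$ is $T$. Its fibre over $0$ is $T+P$, where $\alpha\colon P\to F$ is the projective completion of the line bundle $L=\cO(F)|_F$. The strict transform of $F\times\pp^1$ is a Cartier divisor in $D$. It meets the fibre over $\infty$ in $F$. It misses the copy of $T$ over $0$. It meets $P$ in the zero section $\sigma$, whose normal bundle is $L$.

Let $\mathcal B$ be the modification of $\cA_D$ along this divisor. It restricts to $\cA'$ over $\infty$ and to $\cA$ on the copy of $T$ over $0$. On $P$ we have
\[
H^0(\mathcal B_P)=\alpha^*H^0(\cA_F),\qquad H^1(\mathcal B_P)=\alpha^*(Q|_F)\otimes\cO(-\sigma).
\]
The second sheaf is flat over $P$. By Lemma~\ref{lem:excess},
\[
[M(\mathcal B_P)]^\vv=\ctop\big(E\otimes\cO(-\sigma)\big)\cap\alpha^*[M(\Cbar)]^\vv .
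\]
Apply the virtual pull-back of $M(\mathcal B)\to D$ to the rational equivalence between the two fibres. Then push forward along the proper map $M(\mathcal B)\to M(\cA)$. We get
\[
[M(\cA')]^\vv=[M(\cA)]^\vv+\alpha_*[M(\mathcal B_P)]^\vv .
\]
Now $\alpha_*(1)=0$, and $\alpha_*(\sigma^i)=c_1(L)^{i-1}$ for $i\geq1$. Therefore
\[
\alpha_*\ctop\big(E\otimes\cO(-\sigma)\big)=-\sum_{i\ge1}c_{\rk E-i}(E)\,\big(-c_1(L)\big)^{i-1}=-\ctop(E-L).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}

Let $I$ be the set of pairs $\lambda=(j,F_\lambda)$, where $F_\lambda$ is a reduced irreducible component of the divisor $F_j$ of Proposition~\ref{prop:blowup}. Let $m_\lambda$ be its multiplicity in $F_j$. Write $\cA_\lambda$ for the restriction of $\cA_{j-1}$ to $F_\lambda$. The sheaf $Q_\lambda=H^1(\cA_\lambda)$ is flat over $F_\lambda$. Define
\begin{align*}
\Cbar^\lambda&=\Spec H^0(\cA_\lambda), & \tM^\lambda&=M(\Cbar^\lambda),\\
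E_\lambda&=\pi_*(f^*T_\cX\otimes Q_\lambda), & L_\lambda&=\cO(F_j)|_{F_\lambda}.
\end{align*}
Add the identities of Proposition~\ref{prop:step} for $j=1,\dots,s$, and use $[F_j]=\sum m_\lambda[F_\lambda]$. Since $M(\cA_0)=\tM$, this gives \eqref{eq:split}.

The stacks $M(\cA_{j-1})$ and $M(\cA_j)$ agree away from $F_j$. The part of $M(\cA_{j-1})$ over $F_\lambda$ is $\tM^\lambda$, by Lemma~\ref{lem:excess}. So $\tM^0$ and the $\tM^\lambda$ cover $\tM$. Finally $p_*[\tM]^\vv=[M]^\vv$, because $\widetilde\frM\to\frM^+$ is projective and birational. \qed

\section{Contributions from ghost components}

\subsection{Virtual push forwards}

\begin{construction}
A \emph{core} over $T$ consists of:
\begin{enumerate}
\item[(i)] a disjoint union $C^\ell$ of coloured marked twisted curves whose non-live components are stable;
\item[(ii)] gerbes $\cG_v\to T$ with finite stabilisers $H_v$, and representable maps $\Sigma_e\to\cG_v$ from some of the markings, called \emph{edges}, with at least one edge for each $v$;
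\item[(iii)] a set of further untwisted markings, called \emph{cusps};
\item[(iv)] a distribution of the labels $1,\dots,n$ among the remaining markings (one each) and the gerbes, with a conjugacy class of $\cG_v$ for each label at $v$.
\end{enumerate}
We pinch $C^\ell$ to a coloured family of curves $C^\circ$. At a cusp we keep only the functions with zero derivative. Near $\cG_v\cong BH_v$, the maps in (ii) give an $H_v$-torsor over an \'etale neighbourhood of the edges at $v$. We glue together transversally all its points over these edges, and divide by $H_v$. A map from $C^\circ$ to a separated Deligne--Mumford stack is then a map from $C^\ell$ with zero derivative at the cusps, together with compatible maps from the $\cG_v$.

Fix the discrete data and the bound $b$, and let $\frS$ be the stack of cores. It is \'etale over the stack of the curves $C^\ell$, hence smooth. Let $N$ be the stack of representable maps $C^\circ\to\cX$ of class $\beta$ that contract exactly the ghosts. The inertia of $\cX$ is finite and unramified. So $N$ is proper and quasi-finite over a finite union of products of spaces of twisted stable maps, and Definition~\ref{def:reduced} applies to it.

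From now on $\widetilde\frS$ denotes a resolution of the blow-up of $\frS^+$, which is an isomorphism over the cores without ghosts. We write $\Cbar^\circ\to\widetilde\frS$ for the flat contraction and put $\tN^0=N(\Cbar^\circ)$.
\end{construction}

Fix $\lambda\in I$ and consider the geometric generic curve over $F_\lambda$. Call one of its ghosts \emph{simple} if it has one attaching node, no markings and trivial monodromy. Call a simple ghost \emph{free} if $\Cbar^\lambda$ is smooth at its image. We associate a core to this curve. It has a gerbe for each ghost that is not simple, and a cusp for each simple ghost that is not free. The free ghosts are forgotten.

\begin{lemma}\label{lem:core}
There are a smooth connected stack $F'$, a projective generically finite surjection $F'\to F_\lambda$, a morphism $\mu\colon F'\to\widetilde\frS$ that extends this core, and a finite morphism
\[
\nu\colon\Cbar^\circ_{F'}\to\Cbar^\lambda_{F'} .
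\]
The map $\cO\to\nu_*\cO$ is injective. Its cokernel $\cP$ is flat over $F'$ and has quasi-finite support.
\end{lemma}

\begin{proof}
The stack of curves with a chosen ordered set of nodes is finite over the stack of curves. So after a finite base change $F'\to F_\lambda$, with $F'$ integral, the generic ghosts extend to families $C_v$, glued to a complementary family.

Apply Stein factorisation to $C_v\to\Cbar^\lambda$. In a chart, $C_v$ is the quotient by a finite group of a family of nodal curves, and the Stein factorisation of that family is finite \'etale over $F'$. So we get a gerbe $\cG_v\to F'$ with a representable map to $\Cbar^\lambda$.

The complementary family is a twisted stable map to the fibres of $\Cbar^\lambda\to F'$. Forget the attaching points of the free ghosts and stabilise \cite[\S9]{AV}. This gives $C^\ell\to\Cbar^\lambda$. At a cusp the derivative of this map vanishes generically, since the image is a unibranch singular point. So it vanishes over all of $F'$. We obtain a core and a representable map $C^\circ\to\Cbar^\lambda$ that contracts exactly the ghosts.

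By Lemma~\ref{lem:factor} this defines $F'\to\frS^+$. The generic core has no ghosts. Replace $F'$ by a resolution of the closure of its generic point in $F'\times_{\frS^+}\widetilde\frS$. By Lemmas~\ref{lem:factor} and~\ref{lem:unique}, the map $C^\circ\to\Cbar^\lambda$ factors through $\Cbar^\circ_{F'}$. This defines $\nu$.

On each fibre $\nu$ is finite and birational. The fibres are reduced, so $\cO\to\nu_*\cO$ is injective on every fibre. Both sheaves are flat, so the map is injective with flat cokernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:push}]
Composition with $\nu$ gives the first arrow in
\[
q\colon\ \tM^\lambda\times_{F_\lambda}F'\longrightarrow\tN^0\times_{\widetilde\frS}F'\longrightarrow\tN^0 .
\]
Indeed the maps $\Cbar^\lambda\to\cX$ are finite and representable, so the composite induces the given colouring and monodromy datum on the core.

The relative tangent complex of the first arrow is $\pi_*(f^*T_\cX\otimes\cP)[-1]$, a vector bundle in degree one. The second arrow is a base change of a morphism between smooth stacks. So both are quasi-smooth. Since $\mu^![\widetilde\frS]=[F']$, functoriality shows that $q^![\tN^0]^\vv$ is the virtual class of the source. The source and target are proper, so $q$ is proper.

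Let $k$ be the relative virtual dimension, let $\gamma$ have degree $j$, and let $Z\subset\tN^0$ be an integral closed substack. Then $q_*(\gamma\cap q^![Z])$ lies in $A_{\dim Z+k-j}(Z)$. It vanishes if $j<k$. If $j=k$ it equals $\theta\cdot[Z]$, where $\theta$ is the value at a general point $z\in Z$ of
\begin{equation}\label{eq:theta}
\theta(z)=\deg\big(\gamma\cap q^![z]\big).
\end{equation}
As $q^!$ commutes with Gysin maps, $\theta$ is constant along every curve in $\tN^0$. So it is locally constant. Apply this to a cycle that represents $[\tN^0]^\vv$.
\end{proof}

\subsection{Threefolds}

Let $\cX$ be a threefold whose twisted sectors have age at least one, and let $M=M^1_{g,n}$. A map from a core determines a type $\tau$ and a set of cusps, and these are locally constant on $N$. We use only components on which the $n$ labels have age one. The part of type $\tau$ without cusps is the stack $N_\tau$ of the introduction.

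\begin{lemma}\label{lem:dimension}
The components of $N$ that meet the image of $q$ have virtual dimension at most $d$. Equality holds only if there are no cusps and $\tau$ is tight.
\end{lemma}

\begin{proof}
A space of twisted stable maps of class $\beta_i$ has virtual dimension $c_1(T_\cX)\cdot\beta_i+\sum(1-\age)$, where the sum is over the markings. A cusp adds a marking and imposes three conditions, so it contributes $-2$. A special vertex contributes
\[
\delta_v=\dim V^{H_v}-\sum_{e\text{ at }v}\big(\dim V^{c_e}+\age(c_e)-1\big).
\]
For an untwisted edge the bracket equals $2$. If $H_v$ is trivial then $v$ has no labels. As the ghost is not simple, $v$ has at least two edges, and $\delta_v\le-1$.

Suppose that $H_v$ is non-trivial. A reflection has age less than one, so $\dim V^{H_v}\le1$. For a twisted edge the bracket is at least $\dim V^{c_e}\geq\dim V^{H_v}$. Hence $\delta_v\leq0$. Equality forces all $c_e$ to have age one and $\dim V^{H_v}=\sum_e\dim V^{c_e}$.
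\end{proof}

\begin{remark}\label{rem:linear}
The stack $\cX$ is covered by charts $[U/G]$ with an equivariant \'etale map from $U$ to the tangent representation. So on an \'etale neighbourhood of finitely many points, a map $f$ from a curve to $\cX$ gives a local system $\VV$ with finite monodromy, an isomorphism $f^*T_\cX\cong\VV\otimes\cO$, and a section of $\VV\otimes\cO$. Consider a finite universal homeomorphism to another curve that is injective on functions. It does not change the \'etale topos. So $\VV$ descends, and $f$ descends on that neighbourhood if and only if the section does.
\end{remark}

\begin{lemma}\label{lem:etale}
Let $\tau$ be tight, and let $M_i$ be the moduli spaces of its live vertices. Then $N_\tau\to\prod M_i$ is \'etale. The reduced class of $N_\tau$ given by Definition~\ref{def:reduced} is the pull-back of $\prod[M_i]^\red$.
\end{lemma}

\begin{proof}
The relative tangent complex is $\bigoplus_v[V^{H_v}\to\bigoplus_eV^{c_e}]$. It is acyclic by tightness.

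The map $C^\ell\to C^\circ$ induces an \'etale morphism from $\frS^+$ to the product of the stacks $\frM^+$ of the live vertices. Choose a projective birational model $T$ of $\frS^+$ that maps to $\widetilde\frS$ and to the blow-ups of these factors. Over $T$ we have flat contractions $\Cbar^\ell$ and $\Cbar^\circ$. As in Lemma~\ref{lem:core}, there is a finite map $\Cbar^\ell\to\Cbar^\circ$, and the cokernel $\cP'$ on functions is flat.

The two classes in question are the push-forwards of the virtual classes of two closed substacks of $(N_\tau)_T$. On the first $f$ descends to $\Cbar^\circ$. On the second $f|_{C^\ell}$ descends to $\Cbar^\ell$. By Remark~\ref{rem:linear}, the first is locally cut out of the second by a section of the vector bundle $\pi_*(\VV\otimes\cP')$, and their tangent complexes differ by this bundle. Its rank can be computed at a nearby core without ghosts. There it is $\sum_v\big(\sum_e\dim V^{c_e}-\dim V^{H_v}\big)=0$. So the two derived stacks coincide.
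\end{proof}

\begin{lemma}\label{lem:universal}
Suppose that the core of $\lambda$ has no cusps, and let $\tau$ be tight. For $\gamma=\ctop(E_\lambda-L_\lambda)$, the value of \eqref{eq:theta} at a point of type $\tau$ is independent of that point and of $\cX$. It depends on the $\beta_i$ only through $c_1(T_\cX)\cdot\beta_i$.
\end{lemma}

\begin{proof}
We first show that $\mu$ is proper. The stack $F'$ is proper over a normalised boundary stratum of $\frM^+$. On this stratum there is a representable map $C\to C^\circ$ with connected fibres, and the monodromy datum of $C$ is pulled back from $C^\circ$. So a point of the stratum is a point of $\frS^+$ with the following extra data:
\begin{itemize}
\item extra untwisted markings on $C^\ell$, with a stable one-pointed curve attached at each;
\item for each $v$, a twisted stable map $C_v\to\cG_v$ with connected fibres, glued along the edges.
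\end{itemize}
The first are parametrised by iterated universal curves and spaces of stable curves. The second form a proper family by \cite{AV}. Hence $F'\to\frS^+$ is proper, and so is $\mu$.

The fibres of $C\to\Cbar^\lambda$ are connected and $C\to\Cbar^\circ$ is surjective, so $\nu$ is a universal homeomorphism. Let $\Sigma\subset\Cbar^\circ$ be the image of the gerbes $\cG_v$. Over the generic point of $F'$, the sheaf $\cP$ is supported on $\nu(\Sigma)$, by the definition of a free ghost. By flatness this holds over all of $F'$.

Let $s\in\widetilde\frS(\CC)$, and let $W$ be any vector bundle of rank three on $\Cbar^\circ_s$. A \emph{framing} of $W$ is an isomorphism $W\cong\VV\otimes\cO$ on an \'etale neighbourhood of $\Sigma_s$, where $\VV$ is the local system given by the isotropy representations. Framings exist because the stabilisers are linearly reductive. The local system descends along $\nu$, and $\nu$ is an isomorphism away from $\Sigma$. So a framing descends $W$ to a bundle $\overline W$ on the family $\Cbar^\lambda$ over the proper stack $F'_s$. Put
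\[
\Theta(s,W)=\deg\Big(\ctop\big(\pi_*(\overline W\otimes\cP)\big)\,\ctop\big(\pi_*(\overline W\otimes Q_\lambda)-L_\lambda\big)\cap\mu^![s]\Big).
\]
Any two framings are joined by an open subset of a line, so $\Theta$ does not depend on the framing. In a family of pairs $(s,W)$, a framing on one fibre extends over an \'etale neighbourhood in the base. Since $\mu$ is proper, $\Theta$ is a locally constant function of $(s,W)$.

Now let $z=(s,f)\in\tN^0$. Frame $W=f^*T_\cX$ as in Remark~\ref{rem:linear}. The fibre $q^{-1}(z)$ is the locus in $F'_s$ where $f$ descends along $\nu$. By that remark it is the zero scheme of a section of $\pi_*(\overline W\otimes\cP)$. On this locus $\overline W$ is the pull-back of $T_\cX$, so $\pi_*(\overline W\otimes\cP)$ restricts to the obstruction bundle found in the proof of Theorem~\ref{thm:push}. Therefore $\theta(z)=\Theta(s,f^*T_\cX)$.

Vector bundles on curves are unobstructed. So we can deform $(s,W)$ until $C^\ell$ is smooth. This preserves the representations on the gerbes and markings, and the degrees on the connected components of $C^\ell$. The pairs with $C^\ell$ smooth and with these data fixed form a connected family. Indeed smooth marked curves have connected moduli, so do parabolic bundles of fixed degree and weights, and the gluing data at the $\cG_v$ are torsors under products of general linear groups. Thus $\Theta$ depends only on these data.
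\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Push \eqref{eq:split} forward by $\varpi$. Compute the term of $\lambda$ on $F'$, dividing by the degree of $F'\to F_\lambda$. There $\varpi$ factors through $q$, and the term has dimension $d$. By Theorem~\ref{thm:push} and Lemma~\ref{lem:dimension}, only tight types without cusps contribute. By Lemma~\ref{lem:etale} such a type contributes
\[
\frac{m_\lambda\,\theta}{\deg(F'/F_\lambda)}\,\varpi_*[N_\tau]^\red .
\]
Let $w_g(\tau)$ be the sum of these coefficients. By Lemma~\ref{lem:universal} they can be computed over a general core, without reference to $\cX$. There they do not depend on $b$, nor on $F'$ by the projection formula.

If $\tau$ has several live vertices, each has degree less than $\deg\beta$. If it has one, of genus $g$, then every generic ghost is a rational tail with at least two markings. So the valence is less than $n$.
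\end{proof}

\subsection{A local calculation in type $A$}

Let $\cX$ be as in Theorem~\ref{thm:closed}. If $d<0$ both sides vanish, so assume $d\geq0$.

Every element of age one now fixes a line. So in a tight type every special vertex has one edge, and there is one live vertex. Say that a marking has \emph{local type} $(r,k)$ if it lies in the sector of $e^{2\pi ik/r}\in\mu_r$, where $\mu_r$ is the generic stabiliser. A point in a fibre of $N_\tau\to M^1_{h,n}$ is a choice of subgroups of the groups $\mu_{r}$ and of elements in them for the labels. This depends only on the local types. A label at $v$ has the same image in $X$ as the edge at $v$. So Theorem~\ref{thm:universal} gives
\begin{equation}\label{eq:w}
\sum_gu^{2g}\,\sF_{g,\beta}(t)=\sum_{h,n}\frac{u^{2h}}{n!}\,\big(\sw_{h,d}\cap[M^1_{h,n}]^\red\big),
\end{equation}
with the right-hand side pushed forward to $\Chow(X)$. Here, for markings of local types $(r_1,k_1),\dots,(r_n,k_n)$, the factor $\sw_{h,d}$ is a universal power series in $u^2$ and in variables $t^{(i)}=(t^{(i)}_1,\dots,t^{(i)}_{r_i-1})$. It is evaluated at $t^{(i)}_j=\ev_i^*t_j$. By averaging we take it to be symmetric in the markings.

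\begin{proposition}\label{prop:product}
There are series $W_{r,k}(u,t_1,\dots,t_{r-1})$ such that
\[
\sw_{h,d}=\Big(\frac{\sin(u/2)}{u/2}\Big)^{2h-2+d}\ \prod_{i=1}^nW_{r_i,k_i}\big(u,t^{(i)}\big).
\]
Moreover $W_{r,k}=A_k(u)t_k+O(t^2)$, where $A_k(0)=1$ and $A_k=A_{r-k}$.
\end{proposition}

\begin{proof}
\emph{A test target.} Let $B$ be a smooth curve of genus $h$ with distinct points $p_1,\dots,p_n$. Choose line bundles $L_1,L_2$ with $H^1(L_j)=0$, $h^0(L_1)=0$ and $h^0(L_2)=d$. Start from the fibre product over $B$ of their projective completions. Near $p_i$, let $w$ be a local parameter on $B$, let $\eta$ be a linear fibre coordinate on $L_1$, and put $\xi=1+\eta$ and $(r,k)=(r_i,k_i)$. Replace the first factor by the conic bundle
\[
z_1z_2=w^rz_0^2,\qquad z_1/z_0=w^k\xi,\quad z_2/z_0=w^{r-k}\xi^{-1},
\]
which agrees with it for $w\neq0$. The result is projective, and has a singular line over each $p_i$. Let $\cX$ be the smooth stack with the charts $z_j/z_0=a_j^r$, $w=a_1a_2$ along these lines.

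The elements of $U=H^0(L_1\oplus L_2)\cong\mathbb A^d$ give sections of $X\to B$, of some class $\beta$. They lift to twisted maps with one marking of local type $(r_i,k_i)$ over each $p_i$. Along them the relative canonical bundle of the conic factor is generated near $p_i$ by $d\xi/\xi$. Hence $c_1(T_\cX)\cdot\beta=\chi(L_1\oplus L_2)=d$.

A nearby cycle is again a section. On it $z_1/z_0$ and $z_2/z_0$ still have orders $k$ and $r-k$ at $p_i$, because their product is $w^r$. So $U$ is open in $\Chow(X)$. In an infinitesimal deformation of the twisted map, $a_1a_2=w$ vanishes at the marking, so the marking stays over $p_i$ and $\xi$ stays a unit. Thus these twisted maps form $n!$ copies of the smooth scheme $U$, one for each ordering of the markings.

We claim that no other point of any reduced space lies over $U$. Let $\Cbar\to\cX$ be such a point. The coarse curve of $\Cbar$ is reduced and finite of degree one over $B$, so it is $B$. By flatness the genus is $h$. So every ghost is a rational tail, and has at least two markings, which lie over some $p_i$.

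The eigenfunctions $a_1,a_2$ on a chart of $\Cbar$ extend to eigenfunctions on the flat family over $\widetilde\frM$. On a nearby smooth curve they vanish at every twisted marking in the chart. Their product is a function on the coarse family with a simple zero on the special fibre. So at most one marking lies over $p_i$. Hence there are no ghosts, and the claim follows.

Restrict \eqref{eq:w} to $U$, with $t$ of degree zero. We find that $u^{2h}\sw_{h,d}$ is the coefficient of $[U]$ in $\sum_gu^{2g}\sF_{g,\beta}(t)$. For $n=0$ this is the degenerate contribution of a smooth curve of genus $h$ in a smooth threefold, whose normal bundle has no $H^1$. By \cite[Theorems~2 and~3]{Pa} we then have $\sw_{h,d}=\big(\sin(u/2)/(u/2)\big)^{2h-2+d}$.

\emph{A degeneration.} Let $n\geq1$. Blow up $B\times\mathbb A^1$ at $(p_n,0)$, and let $\epsilon$ be the coordinate on $\mathbb A^1$. Pull back $L_1$ and $L_2$. Repeat the construction along the strict transforms of the $p_i\times\mathbb A^1$, using the parameter $w/\epsilon$ for $i=n$. This degenerates $\cX$ to $\cX'\cup_\Delta\mathcal T_{r,k}$, where $(r,k)=(r_n,k_n)$. Here $\cX'$ is the test target for $p_1,\dots,p_{n-1}$, and $\Delta=\pp^1\times\pp^1$ is a fibre. The tail $\mathcal T_{r,k}\to\pp^1$ is built from trivial bundles, so it depends only on $(r,k)$.

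The sections above form a family $U\times\mathbb A^1$. On the tail they are the constant sections with values in an open set $\Delta^\circ\subset\Delta$. The expanded stable maps lying over this family form an open substack that is proper over $U\times\mathbb A^1$. So the coefficient of $[U]$ may be computed at $\epsilon=0$.

The degeneration formula \cite{AF} is an identity of virtual classes, and we restrict it to this open substack. There is one point of contact with $\Delta$, untwisted and of order one. So the virtual class at $\epsilon=0$ is the Gysin pull-back, along the diagonal of $\Delta$, of the product of the two relative virtual classes, summed over the distributions of genus and markings. The two relative generating series push forward to $u^{2h}\sw'\,[U]$ and $\mathsf v_{r,k}(u,t^{(n)})\,[\Delta^\circ]$, for some series $\sw'$ and $\mathsf v_{r,k}$. Hence $\sw_{h,d}=\sw'\,\mathsf v_{r,k}$.

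Omit the modification at $p_n$. The same argument shows that the series for $p_1,\dots,p_{n-1}$ is $\sw'\,\mathsf v_0$, where $\mathsf v_0=1+O(u^2)$ comes from the tail $\Delta\times\pp^1$. The product formula follows by induction, with $W_{r,k}=\mathsf v_{r,k}/\mathsf v_0$.

The monodromies of the markings on the tail add up to $k$ in $\Z/r$. So $W_{r,k}=A_k(u)t_k+O(t^2)$. In genus zero with one marking there is no ghost, so $A_k(0)=1$. The substitution $\xi\mapsto\xi^{-1}$ identifies $\mathcal T_{r,k}$ with $\mathcal T_{r,r-k}$ and exchanges $a_1$ and $a_2$. So $A_k=A_{r-k}$.
\end{proof}

\begin{proposition}\label{prop:mirror}
We have $W_{r,k}(u,t)=x_k(t)$. In particular $W_{r,k}$ does not depend on $u$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be a projective orbifold surface with a single stacky point, modelled on $[\CC^2/\mu_r]$. Take $\cX=\pp^1\times\mathcal S$ and $\beta=[\pp^1]$, so that $d=2$. If there is a twisted marking, the map to $\mathcal S$ factors through $B\mu_r$. This holds in families, because the normal line bundles $\cL$ and $\cL^{-1}$ have no sections on the curve. Let $H$ be the class of a point of $\pp^1$. In \eqref{eq:w} we replace $t$ by $t+H\dot t$, with $t$ and $\dot t$ of degree zero, and take degrees of zero-cycles. Both sides become quadratic forms in $\dot t$.

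\emph{The standard side.} The virtual class is that of the space of maps to $\pp^1\times B\mu_r$, capped with the Euler class of $R^1\pi_*\cL\oplus R^1\pi_*\cL^{-1}$. This bundle has rank $2g-2+n$. By the equivariant Mumford relation \cite[Proposition~3.2]{BGP},
\[
c\big(R^1\pi_*\cL\oplus(R^1\pi_*\cL^{-1})^\vee\big)=1
\]
in rational cohomology. So only $(g,n)=(0,2)$ contributes. The left-hand side of \eqref{eq:w} is $\frac12\sum\eta_{ij}\dot t_i\dot t_j$, where $\eta_{ij}=\frac1r\delta_{i+j,r}$.

\emph{The reduced side.} The coarse curve of $\Cbar$ maps isomorphically to $\pp^1$. So only $h=0$ occurs, and the sine factor is $1$. The reduced space of $\pp^1\times B\mu_r$ is smooth over $\widetilde\frM$. For monodromies $k_1,\dots,k_n$ with sum divisible by $r$, it maps to $(\pp^1)^n$ with degree $1/r$.

The push-forward of $\cL$ to the coarse family is flat and fibrewise torsion free of rank one, so it is a line bundle. Its $r$-th power maps to $\cO$, injectively on each fibre. The divisor of this map is therefore flat. Over smooth curves it is the sum of the markings with multiplicities $k_l$, so this holds everywhere. Hence $R^1\pi_*\cL$ is a sum of $\sum k_l/r-1$ copies of a line bundle of class $-\sum\frac{k_l}{r}H_l$. For $\cL^{-1}$, replace $k_l$ by $r-k_l$.

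Insert $H$ at two markings, of monodromies $i$ and $j$, and sum over the remaining markings. The right-hand side of \eqref{eq:w} becomes $\frac12\sum G_{ij}(W)\,\dot W_i\dot W_j$. Here $W=(W_{r,k})_k$, the vector $\dot W$ is its derivative in the direction $\dot t$, and
\[
G_{ij}(x)=\frac1r\sum_{n\ge0}\sum_{k_1,\dots,k_n}\frac{x_{k_1}\cdots x_{k_n}}{n!}\int_{(\pp^1)^n}\Big(-\sum_l\tfrac{k_l}rH_l\Big)^{n_1}\Big(-\sum_l\tfrac{r-k_l}rH_l\Big)^{n_2},
\]
where $i+j+\sum k_l=r(n_1+1)$ and $n_1+n_2=n$. Put
\[
P_1=\kappa^r+\sum_k\tfrac krx_k\kappa^k,\qquad P_2=1+\sum_k\tfrac{r-k}rx_k\kappa^k,\qquad P=P_1+P_2 .
\]
The integral is $n_1!\,n_2!$ times a sum over the subsets of size $n_1$ of $\{1,\dots,n\}$. After summing over the $k_l$, all $\binom n{n_1}$ subsets contribute equally, and the factorials cancel. Comparing with the geometric series for $1/P_1$ and $1/P_2$, we find for small $x$ that
\[
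G_{ij}(x)=\frac1{2\pi\sqrt{-1}\,r}\oint_{|\kappa|=1}\frac{\kappa^{i+j-1}\,d\kappa}{P_1P_2}.
\]
The poles inside the circle are zeros of $P_1$. There we may replace $P_2$ by $P$, since $\frac1{P_1P_2}=\frac1{P_1P}+\frac1{P_2P}$. The new form has no residue at infinity, as $i+j<2r$. Let $\kappa_\zeta$ be the root of $P$ near $\zeta$, where $\zeta^r=-1$. Using $rP_1=\kappa P'$ we get
\[
G_{ij}=-\sum_\zeta\frac{\kappa_\zeta^{\,i+j}}{\big(\kappa_\zeta P'(\kappa_\zeta)\big)^2}=-\sum_\zeta\frac{\partial\log\kappa_\zeta}{\partial x_i}\,\frac{\partial\log\kappa_\zeta}{\partial x_j}.
\]
Under the substitution \eqref{eq:mirror} we have $d\log\kappa_\zeta=\frac1r\sum_k\zeta^kdt_k$. Also $\sum_\zeta\zeta^{i+j}=-r\,\delta_{i+j,r}$. So $t\mapsto x(t)$ pulls $G$ back to $\eta$. Its linear part is the identity, because $\partial\log\kappa_\zeta/\partial x_k=\zeta^k/r$ at $x=0$.

\emph{Conclusion.} Equation \eqref{eq:w} says that $W$ also pulls $G$ back to $\eta$. So $\phi=x^{-1}\circ W$ is a formal isometry of the constant form $\eta$, over $\Q[[u^2]]$. Differentiating $\eta(\partial_i\phi,\partial_j\phi)=\eta_{ij}$ shows that $\eta(\partial_k\partial_i\phi,\partial_j\phi)$ is antisymmetric in $i,j$. It is also symmetric in $k,i$, so it vanishes. Thus $\phi$ is affine.

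By Proposition~\ref{prop:product}, $\phi_k=A_kt_k$. The isometry condition gives $A_kA_{r-k}=1$. Since $A_k=A_{r-k}$ and $A_k(0)=1$, we get $A_k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Substitute Propositions~\ref{prop:product} and~\ref{prop:mirror} into \eqref{eq:w}.
\end{proof}

\end{document}
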